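\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Pr{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\htop{h_{\mathrm{top}}}
\def\supp{\operatorname{supp}}

\title{Exponential mixing with zero topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least three we construct a $C^\infty$ diffeomorphism of zero topological entropy with a non-atomic physical measure that is exponentially mixing of all orders. We also construct exponentially mixing measures that have positive entropy but are not $K$, and others that are $K$ but not Bernoulli. This answers all four parts of a question of Dolgopyat, Kanigowski and Rodriguez Hertz. In the positive direction, we show that an exponentially mixing system is never Kakutani equivalent to a rotation.
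\end{abstract}

\tableofcontents

\section{Introduction}

There are two classical ways of saying that a deterministic system behaves randomly. Ergodic theory offers positive entropy, the $K$ property and the Bernoulli property. Each is strictly stronger than the one before it: $K$-systems which are not Bernoulli were found by Ornstein \cite{Or}, and smooth ones by Katok \cite{Ka1} and by Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV}. Probability theory offers decay of correlations, the central limit theorem and large deviations, all for regular observables.

The work of Kanigowski \cite{Kan} on homogeneous systems connects the two. He proved that a $K$ translation on an irreducible quotient of a semisimple Lie group is Bernoulli, by feeding exponential mixing into the method of Ornstein and Weiss \cite{OW}. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} then showed that no algebraic structure is needed: a $C^{1+\alpha}$ diffeomorphism which is exponentially mixing for a smooth measure is Bernoulli. Maldonado \cite{Ma} extended this to SRB measures, and recent applications to skew products are in \cite{DQ,Do}. Polynomial mixing is not sufficient, whatever its degree \cite{DDKN}.

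This leaves open whether the randomness is forced by the rate of mixing alone, or also depends on the regularity of the measure. Let $f$ be a $C^{1+\alpha}$ map with a non-atomic invariant measure $\mu$ which is exponentially mixing for H\"older observables. Question 1.4 of \cite{DKRH} asks:
\begin{enumerate}
\item[(1)] Must $f$ have positive topological entropy?
\item[(2)] Must $\mu$ have positive entropy?
\item[(3)] Must $(f,\mu)$ be $K$?
\item[(4)] Must $(f,\mu)$ be Bernoulli?
\end{enumerate}
As evidence, it is shown there that $\mu$ always has a positive Lyapunov exponent. We prove that even (1) fails, and that it fails for a measure which describes the statistics of an open set of orbits.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold with $\dim M\geq 3$. There are a $C^\infty$ diffeomorphism $f$ of $M$ with $\htop(f)=0$ and a non-atomic invariant probability measure $\mu$ such that:
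\begin{enumerate}
\item[(a)] $\mu$ is exponentially mixing of all orders, with an exponent that does not depend on the order;
\item[(b)] the basin of $\mu$ contains an open set;
\item[(c)] $\mu$ has exponential large deviation bounds for all continuous observables;
\item[(d)] $\mu$ satisfies the central limit theorem for all H\"older observables, with positive variance for some smooth one.
\end{enumerate}
\end{theorem}

The remaining steps of the hierarchy do not collapse either.

\begin{theorem}\label{thm:K}
Let $M$ be a closed manifold with $\dim M\geq2$. Each of the following occurs for some $C^\infty$ diffeomorphism of $M$ and some non-atomic invariant measure which is exponentially mixing of all orders:
\begin{enumerate}
\item[(a)] the entropy is zero;
\item[(b)] the entropy is positive, but the system is not $K$;
\item[(c)] the system is $K$, but not Bernoulli, and not even loosely Bernoulli.
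\end{enumerate}
If $\dim M\geq3$, the basin of the measure can be taken to contain an open set.
\end{theorem}

These results determine the dimensions in which (1) holds.

\begin{corollary}
For $C^{1+\alpha}$ diffeomorphisms of closed $d$-manifolds, $d\geq2$, the answer to (1) is positive if and only if $d=2$. The answers to (2), (3) and (4) are negative for every $d\geq 2$.
\end{corollary}

Indeed, only the case $d=2$ of (1) needs an argument. By \cite[Proposition 1.3]{DKRH}, applied to $f$ and $f^{-1}$, the measure has a positive and a negative exponent. It is therefore a non-atomic ergodic hyperbolic measure, and $\htop(f)>0$ by \cite{Ka2}.

One restriction on the isomorphism type does hold for arbitrary measures.

\begin{theorem}\label{thm:LK}
Let $T$ be a Lipschitz homeomorphism of a compact metric space, and let $\mu$ be an exponentially mixing invariant measure which is not a point mass. Then $(T,\mu)$ is not Kakutani equivalent to an irrational rotation.
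\end{theorem}

For example, time-one maps of horocycle flows have Lebesgue spectrum, but by \cite{Ra} and Theorem \ref{thm:LK} they have no exponentially mixing model. We stress that all the measures we construct are singular. The paper shows what cannot be dropped from the theorem of \cite{DKRH}; it does not address the remaining questions there about volume.

Let us explain the difficulties. For a shift, exponential mixing says that windows of length $cn$ at distance $n$ are independent up to an error $e^{-\eta n}$. If the entropy is zero, a typical word of length $n$ has probability $e^{-o(n)}$, which is far larger than the permitted error. A random choice of words is therefore too crude, and the correlations have to cancel exactly. We arrange this by Carath\'eodory's theorem, following an idea of Koller and Megiddo \cite{KM} on small sample spaces. The closest earlier examples are the mixing $k$-fold independent processes of zero entropy due to Flaminio \cite{Fl}. They control a bounded number of coordinates, while we need windows of length proportional to their distance.

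The second difficulty is that a hierarchical construction usually remembers where its blocks begin, and this memory creates correlations. We cut at local maxima of an independent sequence. These cuts have a short range of dependence, and long gaps between them are superexponentially rare. The physical measure is obtained from a wandering domain near a homoclinic tangency, as in \cite{CV,KS}. The passage from zero entropy to a $K$-system is the skew product used by Feldman \cite{Fe} and Katok \cite{Ka1}.

\textbf{Outline of the paper:} Section \ref{sec:def} contains the definitions and a sketch of the construction. Section \ref{sec:pre} contains two lemmas, on sample spaces and on markers. In Section \ref{sec:proof} we state a symbolic proposition and a realization proposition, deduce Theorems \ref{thm:main} and \ref{thm:K} from them, and then prove both. Theorem \ref{thm:LK} is proved in the appendix, independently of the construction.

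\section{Basic definitions}\label{sec:def}

\subsection{Exponential mixing and independent windows}

Let $T$ be a homeomorphism of a compact metric space preserving a probability measure $\mu$, and let $\|\cdot\|_\alpha$ be the $\alpha$-H\"older norm. We say that $\mu$ is \emph{exponentially mixing of all orders} if for every $\alpha\in(0,1]$ there is $\eta>0$, and for every $r\geq2$ there is $C_r$, such that
\begin{equation}\label{eq:mix}
\Big|\int\prod_{i=1}^r\phi_i\circ T^{t_i}\,d\mu-\prod_{i=1}^r\int\phi_i\,d\mu\Big|\leq C_re^{-\eta n}\prod_{i=1}^r\|\phi_i\|_\alpha
\end{equation}
whenever $|t_i-t_{i'}|\geq n$ for all $i\neq i'$. \emph{Exponential mixing} is the case $r=2$.

Write $S_N\phi=\sum_{t=0}^{N-1}\phi\circ T^t$. We say that $\mu$ has \emph{exponential large deviation bounds} if for every continuous $\phi$ and every $\eps>0$ there is $c>0$ with
$$\mu\Big(\Big|\frac{S_N\phi}{N}-\int\phi\,d\mu\Big|>\eps\Big)\leq 2e^{-cN}\qquad(N\geq1).$$
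The \emph{basin} of $\mu$ is the set of points whose forward orbits equidistribute for $\mu$.

For a finite alphabet $\mathcal A$, let $\sigma$ be the shift on $\mathcal A^\Z$, with the metric $2^{-\min\{|t|:\,y_t\neq y'_t\}}$. For a finite set $E\subset\Z$, let $\|\nu-\nu'\|_E$ be the total variation distance between the marginals of $\nu$ and $\nu'$ on $E$.

\begin{definition}
A shift invariant measure has \emph{independent windows with constant $L\geq1$} if the following holds for every $r\geq2$ and all $n\geq n_r$. Let $I_1,\dots,I_r\subset\Z$ be intervals of length at most $n/L$ at mutual distance at least $n$. Then the joint law of $y|_{I_1},\dots,y|_{I_r}$ is within $e^{-n/L}$, in total variation, of the product of their laws.
\end{definition}

\begin{lemma}\label{lem:windows}
A measure with independent windows is exponentially mixing of all orders. So is its image under any equivariant H\"older map.
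\end{lemma}

\begin{proof}
Let $n$ be large and $k=\lfloor n/(8L)\rfloor$. Each $\phi_i$ is within $2^{-\alpha k}\|\phi_i\|_\alpha$ of a function of the coordinates in $[-k,k]$. The intervals $t_i+[-k,k]$ have length at most $n/(2L)$ and mutual distance at least $n/2$. So the left side of \eqref{eq:mix} is at most
$$\big(2r\,2^{-\alpha k}+2e^{-n/(2L)}\big)\prod_i\|\phi_i\|_\alpha .$$
Bounded $n$ are absorbed in $C_r$. The second claim holds because H\"older functions pull back to H\"older functions.
\end{proof}

A \emph{sliding block code of radius $\rho$} is a shift commuting map $F:A^\Z\to\mathcal A^\Z$ for which $F(u)_t$ depends only on $u|_{[t-\rho,t+\rho]}$. Under the image of a product measure, sets of coordinates at mutual distance greater than $2\rho$ are independent.

\subsection{Loosely Bernoulli systems}

For words $x,y$, let $d(x,y)$ be the least total number of letters which must be deleted from $x$ and $y$ to make them equal. We use the following facts from \cite{Fe,ORW}.
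\begin{itemize}
\item Bernoulli shifts are loosely Bernoulli. The loosely Bernoulli property passes to factors, induced maps and towers.
\item An ergodic aperiodic system of zero entropy is loosely Bernoulli if and only if it is Kakutani equivalent to an irrational rotation.
\item In that case, for every finite partition, every $\eps>0$ and all large $k$, there is a set of $k$-names of measure greater than $1-\eps$, any two of which satisfy $d(x,y)\leq\eps k$.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

We start with the fair coin and modify it infinitely many times. At each stage the process is a sliding block image of an independent source. We cut the source into long blocks at random markers. In each block we replace the product law by a law with small support, chosen so that an observer who sees at most half of the output of that block notices no change. This roughly halves the topological entropy.

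Now take several windows of length $n/40$ at distance $n$. A block longer than $n/20$ has at most half of its sites in these windows, so its modification cannot be seen. A shorter block cannot reach two windows. Hence the windows remain independent. The only errors come from unusually long gaps between markers, and these are superexponentially rare.

Finally, we place the limit subshift in a horseshoe. An additional coordinate, which never increases along orbits, removes the rest of the horseshoe's recurrence. The same coordinate serves as a clock that steers an open set of orbits.

\section{Preliminary results}\label{sec:pre}

\subsection{Small sample spaces}

Let $p$ be a probability vector on a finite set $A$, and let $F:A^\Z\to\{0,1\}^\Z$ be a sliding block code of radius $\rho\geq1$. Put $h=\htop(F(A^\Z))$ and fix $j\geq1$.

Let $n>4\rho$ and $u\in A^{[0,n)}$. The output $F(u)$ is defined on the \emph{core} $[\rho,n-\rho)$. Let $\partial u$ consist of the first and the last $2\rho$ letters of $u$. If $u$ is part of a two-sided sequence, then
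\begin{equation}\label{eq:collar}
\text{the output off the core depends on $u$ only through $\partial u$.}
\end{equation}

A \emph{test} is a function of $u$ of one of the following two types.
\begin{enumerate}
\item[${\bf t1.}$] The pair $(\partial u,F(u)|_E)$, where $E$ is a union of at most $j$ intervals in the core and $|E|\leq n/2$.
\item[${\bf t2.}$] For an interval $I$ in the core, the list consisting of $\partial u$, the first and the last $j$ letters of $F(u)|_I$, and the number of occurrences in $F(u)|_I$ of each word of length at most $j$.
\end{enumerate}
Tests of the second type are needed only for large deviations.

\begin{lemma}\label{lem:car}
For every $\eps>0$ and all large $n$ there is a probability measure $\pi_n$ on $A^n$ such that $|\supp\pi_n|\leq e^{(h/2+\eps)n}$, and every test has the same law under $\pi_n$ as under $p^n$.
\end{lemma}

\begin{proof}
There are at most $(n+1)^{2j}+n^2$ tests. A test of type ${\bf t2}$ takes polynomially many values. The subshift $F(A^\Z)$ has at most $Ce^{(h+\eps)k}$ words of length $k$, so a test of type ${\bf t1}$ takes at most $|A|^{4\rho}C^je^{(h+\eps)n/2}$ values. Hence the number $m$ of pairs (test, value) satisfies $m+1\leq e^{(h/2+\eps)n}$ for large $n$.

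Associate to $u$ the vector $v(u)\in\{0,1\}^m$ which records the value taken by each test. The mean of $v$ under $p^n$ lies in the convex hull of the vectors $v(u)$. By Carath\'eodory's theorem it is a convex combination of at most $m+1$ of them. The coefficients define $\pi_n$.
\end{proof}

\subsection{Markers}

Fix integers $\ell<B$ and $Q$. Let $(\xi_t)_{t\in\Z}$ be independent \emph{labels}, uniform in $\{1,\dots,Q\}$. A site $t$ is a \emph{marker} if $\xi_t>\xi_s$ whenever $0<|s-t|\leq\ell$. Distinct markers are more than $\ell$ apart.

A \emph{block} is an interval $[t,t')$, where $t<t'$ are consecutive markers and $t'-t\leq B$. A site which belongs to no block is \emph{void}.

\begin{lemma}\label{lem:mark}
For every $\ell$ and $K$ there are $B>\ell$ and $Q$ such that $\Pr(0\text{ is void})\leq e^{-KB}$.
\end{lemma}

\begin{proof}
Let $B=4D+1$ and $m=\lfloor D/\ell\rfloor$. If $0$ is void, then one of $[-2D,0]$ and $[1,2D+1]$ contains no marker. It therefore suffices to estimate the probability that $[-D,D]$ contains no marker.

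Suppose this happens and the labels in $[-D-\ell,D+\ell]$ are distinct. From any site of $[-D,D]$ we can then move, by at most $\ell$, to a site with a larger label. So there is a path of $m$ such steps starting at $0$. There are at most $(2\ell)^m$ self-avoiding paths of this kind, and each has increasing labels with probability at most $1/m!$. Thus
$$\Pr(0\text{ is void})\leq 2\,\frac{(2\ell)^m}{m!}+2\,\frac{(2D+2\ell+1)^2}{Q}.$$
The first term decays superexponentially in $D$. Choose $D$ large, and then $Q$ large.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Reduction to two propositions}

\begin{proposition}[Main Proposition]\label{prop:main}
There is a shift invariant probability measure $\mu$ on $\{0,1\}^\Z$ such that:
\begin{enumerate}
\item[(i)] $\htop(\sigma|\supp\mu)=0$;
\item[(ii)] $1/4<\mu(y_0=1)<3/4$;
\item[(iii)] $\mu$ has independent windows with constant $40$;
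\item[(iv)] $\mu$ has exponential large deviation bounds.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:real}
Let $\nu$ be an ergodic shift invariant measure on $\mathcal A^\Z$, and let $M$ be a closed manifold with $\dim M\geq2$. There are a $C^\infty$ diffeomorphism $f$ of $M$ and an injective H\"older map $\pi:\supp\nu\to M$ with $f\circ\pi=\pi\circ\sigma$. If $\dim M\geq3$, one can also arrange that the basin of $\pi_*\nu$ contains an open set and that $\htop(f)=\htop(\sigma|\supp\nu)$.
\end{proposition}

We first deduce the theorems from these propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ be given by Proposition \ref{prop:main}. It is exponentially mixing of all orders by Lemma \ref{lem:windows}. By (ii) it is not a point mass, so, being mixing, it has no atoms. Apply Proposition \ref{prop:real}. We get $\htop(f)=0$, and properties (a), (b) and (c) for $\pi_*\mu$.

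By the theorem of Bj\"orklund and Gorodnik \cite{BG}, exponential mixing of all orders implies the following for every H\"older $\phi$. The sums $N^{-1/2}(S_N\phi-N\int\phi)$ converge in law to a centred Gaussian, whose variance is the sum of the autocovariances of $\phi$.

It remains to find a smooth $\phi$ with positive variance. The sets $\pi\{y_0=0\}$ and $\pi\{y_0=1\}$ are compact and disjoint, so there is a smooth $\phi$ with $\phi\circ\pi=y_0$. Suppose its variance is zero. Since correlations decay exponentially, the centred sums are then bounded in $L^2$. Hence $\phi-\int\phi=\psi\circ f-\psi$ for a real function $\psi\in L^2$. As $\phi$ is almost everywhere an integer, $e^{2\pi i\psi}$ is an eigenfunction with eigenvalue $e^{-2\pi i\int\phi}$. This eigenvalue is not $1$ by (ii), which contradicts mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Lemma \ref{lem:windows} and Proposition \ref{prop:real}, it suffices to find finite-valued processes with independent windows and the required properties. For (a), take $\mu$. For (b), take the product of $\mu$ with the fair coin.

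For (c), give $\{1,2\}^\Z$ the uniform product measure, let $z$ have law $\mu$, and define
$$T(\omega,z)=(\sigma\omega,\sigma^{\omega_0}z).$$
Meilijson \cite{Me} proved that a skew product of this form, with independent non-constant steps and a totally ergodic fibre, is $K$.

Consider the tower over $T$ with height $\omega_0$. The map $(\omega,z,i)\mapsto\sigma^iz$, for $0\leq i<\omega_0$, is a factor map from this tower onto $(\sigma,\mu)$. If $T$ were loosely Bernoulli, then so would be $(\sigma,\mu)$. Since $\mu$ has zero entropy, this contradicts Theorem \ref{thm:LK}.

Define $s_0=0$ and $s_{t+1}=s_t+\omega_t$ for $t\in\Z$. The process
$$W_t=(\omega_t,z_{s_t},z_{s_t+1})$$
determines $(\omega,z)$, so it is isomorphic to $T$. Take intervals $I_1,\dots,I_r$ of length at most $n/100$ at mutual distance at least $n$, with $n$ large. Given $\omega$, the words $W|_{I_i}$ read $z$ on intervals of length at most $n/50$ at mutual distance at least $n-1$. By (iii), their conditional joint law is within $e^{-(n-1)/40}$ of the product of their conditional laws. By stationarity of $\mu$, the $i$-th conditional law depends only on $\omega|_{I_i}$, and these restrictions are independent. Averaging over $\omega$, we see that $W$ has independent windows with constant $100$.
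\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

\textbf{The construction.} We define finite probability spaces $(A_j,p_j)$ and sliding block codes $F_j:A_j^\Z\to\{0,1\}^\Z$ of radius $\rho_j$. Write
$$X_j=F_j(A_j^\Z),\qquad h_j=\htop(X_j),\qquad \nu_j=(F_j)_*p_j^\Z .$$
For $j=0$ take the fair coin, $F_0=\mathrm{id}$ and $\rho_0=1$.

Let $j\geq1$. Apply Lemma \ref{lem:car} to $(A_{j-1},p_{j-1},F_{j-1})$ with this $j$ and with $\eps=2^{-j}$. Choose $\ell_j\geq\max(j,4\rho_{j-1})$ so large that $\pi_n$ is defined for all $n>\ell_j$ and $\log(\ell_j+1)/\ell_j\leq2^{-j}$. By Lemma \ref{lem:mark}, choose $B_j>\ell_j$ and $Q_j$ so that
\begin{equation}\label{eq:void}
\theta_j:=\Pr(0\text{ is void})\leq e^{-100jB_j}.
\end{equation}
Let
$$A_j=\{1,\dots,Q_j\}\times\prod_{\ell_j<n\leq B_j}\supp\pi_n ,$$
and let $p_j$ be the product of the uniform measure and the measures $\pi_n$. Thus each site carries a label and one word of every possible block length.

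Define $G_j:A_j^\Z\to A_{j-1}^\Z$ as follows. On a block $[t,t+n)$, write the word of length $n$ carried by the site $t$. On void sites, write a fixed letter of $A_{j-1}$. This is a sliding block code of radius $B_j+\ell_j$. Put
$$F_j=F_{j-1}\circ G_j,\qquad \rho_j=\rho_{j-1}+B_j+\ell_j\leq3B_j .$$
Then $X_j\subset X_{j-1}$, and $\ell_j$ and $\rho_j$ increase to infinity. Given the labels, the words written on different blocks are independent, and a block of length $n$ has law $\pi_n$.

\medskip
\textbf{Entropy.} We count the words of length $N$ in $G_j(A_j^\Z)$. There are at most $(\ell_j+1)^{N/\ell_j+1}$ possible sets of markers in the window. Between consecutive markers at distance $n$ there are at most $e^{(h_{j-1}/2+2^{-j})n}$ possible words. Each of the two end pieces is either constant or has length at most $B_j$. Therefore
$$h_j\leq\htop(G_j(A_j^\Z))\leq h_{j-1}/2+2^{1-j}.$$
It follows that $h_j\to0$.

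\medskip
\textbf{Long blocks cannot be seen.} For $N>0$ define a measure $\nu_j^N$ as follows. Keep the output of $G_j$ on the blocks of length at most $N$. Fill all other sites with new independent letters of law $p_{j-1}$, and then apply $F_{j-1}$. We note two properties.
\begin{itemize}
\item $\nu_j^N$ is the image of a product measure under a sliding block code of radius at most $N+\ell_j+\rho_{j-1}$.
\item If $N\leq\ell_j$, then no block is kept, and $\nu_j^N=\nu_{j-1}$.
\end{itemize}

\begin{lemma}\label{lem:comp}
Let $E$ be a union of at most $j$ finite intervals. Suppose that every interval with more than $N$ points has at most half of its points in $E$. Then
$$\|\nu_j-\nu_j^N\|_E\leq3B_j|E|\,\theta_j .$$
\end{lemma}

\begin{proof}
The probability that some void site lies within $\rho_{j-1}$ of $E$ is at most $3B_j|E|\theta_j$. Fix labels for which this does not happen. The output on $E$ is then a function of the independent words on finitely many blocks. The two constructions differ only in that a block of length $n>N$ has law $\pi_n$ in the first and $p_{j-1}^n$ in the second.

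Change these laws one block at a time. Fix the words on all the other blocks. By \eqref{eq:collar}, the output on $E$ is a function of $\partial u$ and of the output on the part of $E$ in the core of the given block. That part is a union of at most $j$ intervals and has at most $n/2$ points. So the output on $E$ is a function of a test of type ${\bf t1}$, and its law does not change.
\end{proof}

\textbf{The limit, and properties (i) and (ii).} Apply Lemma \ref{lem:comp} to an interval $I$, with $N=2|I|$. If $\ell_j\geq2|I|$, we get
$$\|\nu_j-\nu_{j-1}\|_I\leq3B_j|I|\theta_j .$$
By \eqref{eq:void}, $\sum_j3B_j\theta_j<1/4$. Hence $\nu_j$ converges weakly to a shift invariant measure $\mu$, and the case $I=\{0\}$ gives (ii). The support of $\mu$ lies in every $X_j$, which gives (i).

\medskip
\textbf{Property (iii).} Let $E=I_1\cup\dots\cup I_r$, where the intervals have length at most $n/40$ and mutual distance at least $n$. Put $N=n/20$, and let $J$ be the largest index with $\ell_J\leq N$. We take $n$ so large that $J\geq r$ and $n\geq2$.

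An interval with more than $N$ points has at most half of its points in $E$. This is clear if it meets at most one $I_i$. If it meets $q\geq2$ of them, it has at most $qn/40$ points in $E$ and at least $(q-1)(n-1)$ points outside $E$. So Lemma \ref{lem:comp} applies for all $j\geq J$.

If moreover $n\leq20B_j$, then $|E|\leq jB_j/2$, and the lemma and \eqref{eq:void} give
\begin{equation}\label{eq:err}
\|\nu_j-\nu_j^N\|_E\leq\tfrac32\,jB_j^2e^{-100jB_j}\leq4^{-j}e^{-20B_j}\leq4^{-j}e^{-n}.
\end{equation}
For $j>J$ we have $N<\ell_j<B_j$. So \eqref{eq:err} holds, and $\nu_j^N=\nu_{j-1}$. Summing over $j>J$, we obtain
$$\|\mu-\nu_J\|_E\leq\sum_{j>J}4^{-j}e^{-n}.$$

We now distinguish two cases.
\begin{itemize}
\item If $n>6B_J$, put $\nu^*=\nu_J$. It comes from a code of radius $\rho_J\leq3B_J<n/2$.
\item If $n\leq6B_J$, put $\nu^*=\nu_J^N$. It comes from a code of radius at most $N+\ell_J+\rho_{J-1}\leq3N<n/2$, and \eqref{eq:err} holds for $j=J$.
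\end{itemize}
In both cases the $r$ windows are exactly independent under $\nu^*$, and $\|\mu-\nu^*\|_E\leq2\cdot4^{-J}e^{-n}$. The same bound holds for the marginal on each $I_i$. So under $\mu$ the joint law differs from the product of the marginals by at most $2(r+1)4^{-J}e^{-n}\leq e^{-n}$. This proves (iii).

\medskip
\textbf{Property (iv).} We use the following consequence of H\"older's inequality. If the variables $V_0,\dots,V_{N-1}$ are independent within each residue class modulo $R$, then
\begin{equation}\label{eq:holder}
\E\,e^{\sum_tV_t}\leq\prod_t\big(\E\,e^{RV_t}\big)^{1/R}.
\end{equation}

By uniform approximation and shift invariance, we may assume that $|\phi|\leq1$ and that $\phi$ depends only on the coordinates in $[0,m)$. Write $S=S_N\phi$, and let $j\geq m$ and $0\leq\lambda\leq1$. We claim that
\begin{equation}\label{eq:mgf}
\int e^{\lambda S}d\nu_j\leq\exp\big(Ne^{-80jB_j}\big)\int e^{\lambda S}d\nu_{j-1}.
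\end{equation}

Fix the labels at stage $j$, and the words on all blocks but one. The sum $S$ is determined by the numbers of occurrences of words of length $m$ in the output on $[0,N+m-1)$. By \eqref{eq:collar}, it is a function of a test of type ${\bf t2}$ of the remaining block. So we may change the law of every block to the product law without changing the law of $S$.

The resulting source can be realized as a sequence $U$ of law $p_{j-1}^\Z$, independent of the labels, which is overwritten on the void sites. Overwriting changes $S$ by at most $2V$, where $V$ is the number of $t\in[0,N)$ for which $[t-\rho_{j-1},t+m+\rho_{j-1}]$ contains a void site. Each of these events has probability at most $4B_j\theta_j$ and depends on the labels in an interval of length at most $8B_j$. By \eqref{eq:holder} with $R=10B_j$,
$$\E\,e^{2V}\leq\big(1+4B_j\theta_je^{20B_j}\big)^{N/(10B_j)}\leq\exp\big(Ne^{-80jB_j}\big).$$
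Since $V$ is independent of $U$, this proves \eqref{eq:mgf}.

We have $B_i\geq\rho_j$ for $i>j$. Iterating \eqref{eq:mgf} and passing to the limit gives
$$\int e^{\lambda S}d\mu\leq\exp(Ne^{-\rho_j})\int e^{\lambda S}d\nu_j .$$
Let $R_j=2\rho_j+m$ and $a_j=\int\phi\,d\nu_j$. By \eqref{eq:holder} and Hoeffding's lemma,
$$\int e^{\lambda(S-Na_j)}d\nu_j\leq e^{\lambda^2R_jN/2}.$$
For $\eps\in(0,1)$, the choice $\lambda=\eps/R_j$ yields
$$\mu\big(S\geq N(a_j+\eps)\big)\leq\exp\Big(-N\Big(\frac{\eps^2}{2R_j}-e^{-\rho_j}\Big)\Big).$$
For large $j$ the inner bracket is positive and $|a_j-\int\phi\,d\mu|<\eps$. The same argument applies to $-\phi$. This proves (iv) and completes the proof of Proposition \ref{prop:main}. \qed

\subsection{Proof of Proposition \ref{prop:real}}

\textbf{A horseshoe with a tangency.} Let $\mathcal A=\{0,\dots,q-1\}$ with $q\geq2$, and put
$$\lambda=10q,\qquad\kappa=\lambda^{-3},\qquad c_a=\frac a{2q},\qquad D=\max(2,\dim M-1).$$
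Write points of $\R^D$ as $x=(u,s,w)$, where $u,s\in\R$ and $w\in\R^{D-2}$. Inside $[-1,1]^D$ consider the boxes
$$V_a=\{|u-c_a|\leq1/\lambda\}\quad(a\in\mathcal A),\qquad V_*=\{|u+\tfrac12|\leq\tfrac1{10},\ |s|\leq\tfrac1{10}\}.$$
Define
$$g(u,s,w)=\begin{cases}(\lambda(u-c_a),\ \kappa s+c_a,\ w/2)&\text{on }V_a,\\ (s,\ -u-1,\ w/2)&\text{on }V_*.\end{cases}$$
The boxes are disjoint, so are their images, and the affine maps preserve orientation. By the disc theorem \cite{Pa}, $g$ extends to a diffeomorphism of $\R^D$ which is joined to the identity by a compactly supported isotopy.

The map
$$\pi(y)=\Big(\sum_{i\geq0}\lambda^{-i}c_{y_i},\ \sum_{i\geq1}\kappa^{i-1}c_{y_{-i}},\ 0\Big)$$
is injective and H\"older, and $g\circ\pi=\pi\circ\sigma$. Its image is the set of points whose whole orbit stays in $\bigcup_{a\in\mathcal A}V_a$. If $\dim M=2$, we put $g$ in a chart and are done. From now on $\dim M=D+1$.

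\medskip
\textbf{A pseudo-orbit.} Choose $z\in\supp\nu$ in the basin of $\nu$. For $k\geq1$ let $m_k=\lceil\sqrt k\,\rceil$ and
$$v^k=0^{m_k}\,z_0\cdots z_{k-1}\,0^{m_k}.$$
The length $N_k$ of $v^k$ satisfies $N_{k+1}\leq2N_k$. We shall construct an open set of orbits with the itinerary
\begin{equation}\label{eq:itin}
v^1*v^2*v^3*\cdots .
\end{equation}
Let $T_k=O(k^2)$ be the time of the $k$-th symbol $*$, counting from time $0$.

There is a unique $u_k$ such that the point $(u_k,-\frac12,0)$ has itinerary $v^k$ and arrives after $N_k$ steps at a point of the form $(-\frac12,s_k,0)$. Along this orbit segment $|u|\leq0.6$. The runs of zeros give $|u_k|\leq\lambda^{-m_k}$ and $|s_k|\leq\kappa^{m_k}$. The next image under $g$ is $(s_k,-\frac12,0)$. To continue with $v^{k+1}$ we translate in the $u$ direction by
$$e_k=u_{k+1}-s_k,\qquad|e_k|\leq2\lambda^{-\sqrt k}.$$

Apply the same sequence of maps to a nearby point. Suppose that at the start of $v^k$ this point is $(u_k+a_k,-\frac12+b_k,w)$, where $w\in[-1,1]^{D-2}$ and
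\begin{equation}\label{eq:track}
\lambda^{N_k}|a_k|\leq\tfrac1{10},\qquad|b_k|\leq\tfrac1{10}.
\end{equation}
Then it has itinerary $v^k*$, and after the translation
$$a_{k+1}=\kappa^{N_k}b_k,\qquad b_{k+1}=-\lambda^{N_k}a_k .$$
Since $\lambda^{N_{k+1}}\kappa^{N_k}\leq1$, condition \eqref{eq:track} holds for $k+1$. Thus there is an open set $O_0\subset\R^D$ of points which follow \eqref{eq:itin} forever.

\medskip
\textbf{The clock.} Let $\beta$ be a smooth function supported in $(-\frac12,\frac12)$ and equal to $1$ on $[0,\frac14]$. Put
$$e(t)=\sum_{k\geq1}e_k\,\beta(1/t-T_k-1)\quad(t>0),\qquad e(t)=0\quad(t\leq0).$$
The numbers $e_k$ decay faster than every power of $1/T_k$, so $e$ is smooth.

Let $P_e$ be the time-$e$ map of a compactly supported vector field which equals $\partial_u$ on $[-2,2]^D$. Put $g_t=P_{e(t)}\circ g$ for $|t|\leq1$. Extend this to a smooth family of diffeomorphisms, supported in a common compact set, with $g_t=\mathrm{id}$ for $|t|\geq2$. Let $H(x,t)=(g_t(x),t)$.

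Let $\chi\geq0$ be smooth, compactly supported and equal to $1$ on $[-2,2]^D\times[0,1]$. Let $\Theta$ be the time-one map of $-\chi t^2\partial_t$. On that box it acts by $t\mapsto t/(1+t)$, so it increases $1/t$ by one. Put
$$f_0=\Theta\circ H,\qquad O=O_0\times\{1<1/t<5/4\}.$$
For a point of $O$, at time $n$ we have $n+1<1/t<n+5/4$. So the translation by $e_k$ is applied at time $T_k$, and no translation is applied at other times. Every point of $O$ therefore follows \eqref{eq:itin}, while $t\to0$.

Consider a time at which the itinerary is at the letter $z_i$ of some $v^k$, with $R\leq i<k-R$. At that time the first coordinate $x$ of the orbit is within $O(2^{-R})$ of $\pi(\sigma^iz)$. The symbols $*$ and the added zeros have density zero, and $N_k=o(T_{k-1})$. Since $z$ is in the basin of $\nu$, every orbit from $O$ equidistributes for $\pi_*\nu$, placed in the slice $t=0$. We identify that slice with $\R^D$.

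Let $\mathcal K$ be the closure of $\bigcup_{n\geq0}f_0^n(O)$. It is compact, $f_0(\mathcal K)\subset\mathcal K$, and it contains $\pi(\supp\nu)$. On $\mathcal K\cap\{t=0\}$ the map $f_0$ equals $g$.

\medskip
\textbf{Removing the other recurrence.} Choose a bounded open box $U\subset\R^{D+1}$ which contains $\mathcal K$ and the supports of $H$ and $\Theta$. Identify a neighbourhood of $\overline U$ with a chart of $M$. Let $\psi\geq0$ be a smooth function on $M$ whose zero set is exactly $\mathcal K\cup(M\setminus U)$. Let $\Psi$ be the time-one map of $-\psi\partial_t$, and define
$$f=\Psi\circ f_0 .$$
Then $f=f_0$ on $\mathcal K$, and $f$ is the identity outside $U$. In particular, $f\circ\pi=\pi\circ\sigma$ on $\supp\nu$, and $O$ lies in the basin of $\pi_*\nu$.

It remains to bound $\htop(f)$ from above. On $U$ we have $t\circ f\leq t$, and equality at a point forces its image to lie in $\mathcal K$. For an invariant measure on $U$, equality holds almost everywhere. Such a measure is therefore carried by $\mathcal K$. On $\mathcal K$ we have $t\circ f=t/(1+t)$, so it is carried by $\mathcal K\cap\{t=0\}$.

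The forward orbit of a point in this set stays in the boxes, and each finite piece of its itinerary occurs arbitrarily late in \eqref{eq:itin}. As $m_k\to\infty$, such a piece has the form $0^av0^b$, where $v$ is either $*$ or a word of $\supp\nu$. In particular, the itinerary contains at most one $*$. By Poincar\'e recurrence, the measure is carried by $\pi(\Omega)$, where $\Omega\subset\mathcal A^\Z$ is the subshift whose words have the form $0^av0^b$ with $v$ a word of $\supp\nu$.

The number of words of length $N$ in $\Omega$ is at most $(N+1)^2$ times the corresponding number for $\supp\nu$. By the variational principle, $\htop(f)\leq\htop(\sigma|\supp\nu)$. The reverse inequality holds because $\pi$ is an embedding. \qed

\section{Appendix: Proof of Theorem \ref{thm:LK}}

\textbf{A partition with independent pairs of windows.} Choose distinct points $x_0,x_1\in\supp\mu$. Choose a radius $s$, smaller than their distance, at which $s\mapsto\mu(B(x_0,s))$ is differentiable. The ball $P=B(x_0,s)$ satisfies $0<\mu(P)<1$. For small $\delta$, its indicator agrees with a $\delta^{-1}$-Lipschitz function with values in $[0,1]$, outside a set of measure $O(\delta)$. Let $Z_t=1_P\circ T^t$.

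Let $\Lambda\geq1$ be a Lipschitz constant for $T$. Taking products, we see that the indicator of a cylinder of length $k$ agrees with a function of Lipschitz norm $O(k\Lambda^k/\delta)$, with values in $[0,1]$, outside a set of measure $O(k\delta)$. We apply exponential mixing to these functions and sum over the $4^k$ pairs of words. Two windows of length $k$ at distance at least $n$ are then independent up to
$$O\big(4^k(e^{-\eta n}k^2\Lambda^{2k}\delta^{-2}+k\delta)\big)$$
in total variation. Take $\delta=e^{-4k}$. We obtain an integer $L\geq1$ such that, for all large $k$,
\begin{equation}\label{eq:pair}
\begin{gathered}\text{two windows of length at most $k$ at distance at least $Lk$}\\ \text{are independent up to $e^{-k}$.}\end{gathered}
\end{equation}

\medskip
\textbf{Exact coincidences.} Let $Z'$ be an independent copy of $Z$, and put
$$c(k)=\Pr\big(Z|_{[0,k)}=Z'|_{[0,k)}\big).$$
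The sequence $c(k)$ is non-increasing and $c(1)<1$. By \eqref{eq:pair},
$$c((L+2)k)\leq c(k)^2+2e^{-k}.$$
Hence $c(k)\to0$. For a large fixed $k_*$, induction then gives $c((L+2)^ik_*)\leq\frac14e^{-2^i}$ for all $i\geq0$. In particular,
\begin{equation}\label{eq:coll}
c(k)\leq k^{-20}\quad\text{for arbitrarily large }k.
\end{equation}

\medskip
\textbf{Approximate coincidences.} For $\eps\leq1/2$ let
$$q(k,\eps)=\Pr\big(d(Z|_{[0,k)},Z'|_{[0,k')})\leq\eps k\ \text{ for some }k'\big).$$
Any such $k'$ lies in $[k/2,2k]$. Let $k$ be large, and let $\delta\in(0,1]$ and an integer $m$ satisfy $(1+\delta)\eps\leq1/2$ and $m\geq(8L+12)/\delta$. We claim that
\begin{equation}\label{eq:rec}
q(mk,\eps)\leq4(mk)^4\big(q(k,(1+\delta)\eps)^2+2e^{-2k}\big).
\end{equation}

Suppose that $x=Z|_{[0,mk)}$ and an initial word $y$ of $Z'|_{[0,\infty)}$ satisfy $d(x,y)\leq\eps mk$. Cut $x$ into words $x_1,\dots,x_m$ of length $k$. An optimal matching gives a decomposition $y=y_1\cdots y_m$ with $\sum_id(x_i,y_i)\leq\eps mk$. Call $i$ \emph{good} if $d(x_i,y_i)\leq(1+\delta)\eps k$. At least $m\delta/(1+\delta)\geq4L+6$ indices are good, and for each of them $k/2\leq|y_i|\leq2k$.

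Let $i$ and $i'$ be the first and the last good index. The words $x_i$ and $x_{i'}$ are at distance at least $2Lk$. The starting points of $y_i$ and $y_{i'}$ differ by at least $(2L+2)k$, so the windows of length $2k$ which begin there are also at distance at least $2Lk$.

There are at most $4(mk)^4$ choices for $i$, $i'$ and the two starting points. Fix one, and apply \eqref{eq:pair}, with $2k$ in place of $k$, to both $Z$ and $Z'$. The probability that both pairs are close is at most $q(k,(1+\delta)\eps)^2+2e^{-2k}$. This proves \eqref{eq:rec}.

\medskip
\textbf{Conclusion.} Take a large $k_1$ satisfying \eqref{eq:coll}, and define
$$\eps_1=\frac1{2k_1},\qquad k_{i+1}=(8L+12)\,i^2k_i,\qquad\eps_{i+1}=\frac{\eps_i}{1+i^{-2}}.$$
If $k_1$ is large enough, then $k_{i+1}\leq k_i^{3/2}$ for all $i$. Since $\eps_1k_1<1$, we have $q(k_1,\eps_1)=c(k_1)\leq k_1^{-20}$. If $q(k_i,\eps_i)\leq k_i^{-20}$, then \eqref{eq:rec} gives
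$$q(k_{i+1},\eps_{i+1})\leq4k_{i+1}^4\big(k_i^{-40}+2e^{-2k_i}\big)\leq k_{i+1}^{-20}.$$
The numbers $\eps_i$ decrease to some $\eps_\infty>0$. Therefore
$$\Pr\big(d(Z|_{[0,k_i)},Z'|_{[0,k_i)})\leq\eps_\infty k_i\big)\longrightarrow0 .$$
If $(T,\mu)$ were Kakutani equivalent to an irrational rotation, this probability would be at least $(1-\eps_\infty)^2$ for large $i$, by the criterion in Section \ref{sec:def}. This contradiction proves the theorem. \qed

\end{document}
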